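\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sub}{\subseteq}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\norm}[1]{\lVert #1\rVert}

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\begin{document}

\title{Stein--Tomas estimates for smooth manifolds of large codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the $L^2\to L^q$ theorem of Stein and Tomas, including its variable coefficient form, to dimension $d$ and codimension $m$, in the range $q>2+4m/d$. This range is optimal up to the endpoint. The hypothesis is an open condition on the second fundamental form, and it allows the Gaussian curvature to vanish in many normal directions at every point. For large $d$ and $100\le m\le d^2/9$, it holds at every point of a generic closed submanifold.
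\end{abstract}

\maketitle

\section{Introduction}

The theorem of Tomas \cite{Tomas} and Stein \cite{Stein86} gives the sharp $L^2$ Fourier restriction estimate for hypersurfaces of nonzero Gaussian curvature. Stein proved it for the oscillatory integral operators of H\"ormander \cite{Hormander}, and in this form it underlies many estimates for dispersive equations and eigenfunctions.

Much less is known when the curvature vanishes. Li and Yang \cite{LY21} proved decoupling for all smooth surfaces in $\R^3$, and Li \cite{Li} went on to prove $L^2$ restriction estimates for them. In \cite{LY25}, Li and Yang treat symmetric hypersurfaces in higher dimensions, and they identify the geometry of the zero set of the Gaussian curvature as the main obstacle to going further.

In higher codimension this obstacle cannot be removed by a perturbation. There is one Gaussian curvature for each normal direction. Once the codimension exceeds the dimension, some of these curvatures vanish at every point of every manifold. In this paper we prove the optimal $L^2$ restriction estimate, except for the endpoint, by an argument that does not examine the zero set at all. It applies to generic manifolds whose codimension is as large as a fixed multiple of the square of the dimension. The precise statements are Theorems \ref{thm:main} and \ref{thm:generic}.

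\subsection{Oscillatory integral operators in higher codimension}

Throughout the paper,
\[
d,m\ge1,\qquad n=d+m,\qquad q_0=2+\frac{4m}{d}.
\]
Let $\Psi(x,\xi)$ be a smooth real function on an open subset of $\R^n\times\R^d$, and let $b$ be a smooth function with compact support in that set. We study
\[
T_\lambda f(x)=\int_{\R^d}e^{i\lambda\Psi(x,\xi)}b(x,\xi)f(\xi)\,d\xi,\qquad \lambda\ge1,
\]
under the standing assumption
\begin{equation}\label{eqn:rank}
\operatorname{rank}\partial_x\partial_\xi\Psi=d.
\end{equation}
The vectors $v\in\R^n$ with $(v\cdot\partial_x)\partial_\xi\Psi(x,\xi)=0$ then form a space of dimension $m$. On this space we define the {\it curvature pencil}
\[
M_{x,\xi}(v)=(v\cdot\partial_x)D^2_\xi\Psi(x,\xi).
\]
If $\Psi=x\cdot\Phi(\xi)$, this is the second fundamental form of $\Phi$.

In general, a {\it pencil} is a linear map $M$ from $\R^m$ to the space $\Sym_d$ of real symmetric $d\times d$ matrices, which we also view as bilinear forms. We write $\bar a$ for the mean of the coordinates of a vector $a$.

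\begin{defn}\label{defn:curved}
A pair $(a,w)\in\R^d\times\R^m$ is admissible for $M$ if there are bases $(e_i)$ of $\R^d$ and $(\tau_k)$ of $\R^m$ such that
\[
M(\tau_k)(e_i,e_j)\ne0\quad\Longrightarrow\quad a_i+a_j\le w_k.
\]
\begin{itemize}
\item $M$ is semistable if $2\bar a\le\bar w$ for every admissible pair.
\item $M$ is strongly curved if every admissible pair satisfies
\begin{equation}\label{eqn:strong}
2\bar a\le\tfrac12\bigl(\bar w+\min_kw_k\bigr).
\end{equation}
\end{itemize}
\end{defn}

Both notions are independent of coordinates. The first is the Hilbert--Mumford criterion for the action of $SL_d\times SL_m$, which is behind Gressman's affine curvature \cite{G19}. At the other extreme, if every nonzero $M(\tau)$ is invertible and $M$ is injective, then $2\bar a\le\min_kw_k$. Condition \eqref{eqn:strong} lies halfway between the two. For $m=1$, all three say that the Gaussian curvature is nonzero.

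\subsection{Main results}

\begin{thm}[Stein's theorem in higher codimension]\label{thm:main}
Suppose that \eqref{eqn:rank} holds and that $M_{x,\xi}$ is strongly curved at every point of the support of $b$. Then for every $q>q_0$,
\begin{equation}\label{eqn:main}
\norm{T_\lambda f}_{L^q(\R^n)}\lesssim_{\Psi,b,q}\lambda^{-n/q}\norm f_{L^2(\R^d)}.
\end{equation}
For $q=q_0$ the same holds with an extra factor $C_\eps\lambda^\eps$, for every $\eps>0$.
\end{thm}

Let $X$ be a compact smooth $d$-manifold with a smooth positive measure, and let $\Phi:X\to\R^n$ be a smooth immersion. Its extension operator is $E_\Phi f(x)=\int_Xe^{ix\cdot\Phi}f$. Taking $\Psi=x\cdot\Phi(\xi)$ in charts and letting $\lambda\to\infty$ gives the following.

\begin{cor}[Restriction for strongly curved manifolds]\label{cor:extension}
If the second fundamental form of $\Phi$ is strongly curved everywhere, then
\begin{equation}\label{eqn:extension}
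\norm{E_\Phi f}_{L^q(\R^n)}\lesssim\norm f_{L^2(X)}\qquad\text{for all }q>2+\frac{4m}d.
\end{equation}
\end{cor}

No immersion satisfies this estimate for any $q<q_0$. Indeed, if $f$ is the indicator function of a $\delta$-ball, then $|E_\Phi f|\sim\delta^d$ on a box of volume $\sim\delta^{-d-2m}$.

The second theorem says that the hypothesis is typically satisfied.

\begin{thm}[Generic manifolds]\label{thm:generic}
There is an absolute constant $d_0$ such that the following holds whenever $d\ge d_0$ and $100\le m\le d^2/9$.
\begin{enumerate}
\item The pencils that are not strongly curved lie in a semialgebraic set of codimension greater than $d$.
\item For every closed smooth $d$-manifold $X$, the estimate \eqref{eqn:extension} holds for an open dense subset of the smooth immersions $\Phi:X\to\R^{d+m}$, in the $C^\infty$ topology.
\end{enumerate}
\end{thm}

In (2), no part of $X$ is discarded and no curvature weight is needed. This is unlike the case of closed hypersurfaces, where parabolic points can persist under perturbation. The order $d^2$ is best possible. If $m>d(d+1)/2$, then $M(\tau)=0$ for some $\tau\ne0$, so the box above can be lengthened by a factor $\delta^{-1}$ and \eqref{eqn:extension} fails. Explicit strongly curved pencils, including ones in low dimensions, are given in Proposition \ref{prop:example}.

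\subsection{Restriction for manifolds of nonvanishing affine curvature}

We expect the following to be the full truth.

\begin{conj}\label{conj}
Theorem \ref{thm:main} holds with ``semistable'' in place of ``strongly curved''.
\end{conj}

For quadratic manifolds, semistability is necessary for \eqref{eqn:extension}, as one sees by testing on boxes with sides $s^{a_i}$. See \cite{G19,CLMP} for more on the necessary conditions.

The classical sufficient condition goes back to Christ \cite{Christ} and Mockenhaupt \cite{Mock}. For a quadratic manifold it asks that $|\det M(\tau)|^{-\gamma}$ be integrable on the unit sphere for all $\gamma<m/d$. Such manifolds exist only when $m\le d$; see \cite{CLMP,Deodhar}. For $m>d$, the results in the literature that we know to reach the exponent $q_0$ concern special algebraic manifolds, as in \cite{Oberlin}. Theorem \ref{thm:main} allows arbitrary higher order terms and variable coefficients.

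We do not prove Conjecture \ref{conj}, nor the endpoint $q=q_0$ without loss. The method also gives nothing new for hypersurfaces of vanishing curvature. A strongly curved pencil has $\operatorname{rank}M(\tau)>d/2$ for all $\tau\ne0$ (Proposition \ref{prop:example}). Symmetric matrices of rank $d/2$ have codimension about $d^2/8$, so the constant $1/9$ in Theorem \ref{thm:generic}(1) cannot be raised beyond $1/8$.

\subsection{Main ideas}

\subsubsection{Wave packets and visibility}
Write $f$ as a superposition of wave packets, with coefficient $F(z)$ at the point $z$ of the phase space $\R^{2d}$. Then $|T_\lambda f(x)|$ is controlled by integrals of $|F|$ over $d$-dimensional graphs. Guth's visibility lemma \cite{Guth}, developed by Zhang \cite{Zhang} and Gressman \cite{G22}, bounds all of these integrals at once after a weight $J$ is inserted. If each packet is kept only at the times where $J\sim\sigma$, we lose $\sigma^{-1}$ in $L^\infty$. By orthogonality at each fixed time, we gain the measure of this set of times in $L^2$. We therefore need $J^{-4m/d}$ to be integrable along each packet.

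\subsubsection{A sublevel set estimate}
Gressman \cite{G23,G24} related integrability of this kind to semistability, in his work on Radon-like transforms. In our setting semistability gives only half of the required exponent, and the full exponent is false even for the paraboloid. Our main observation is that under \eqref{eqn:strong} the failure is confined to boundedly many small balls. The proof measures the volume of a semialgebraic map into a Grassmannian.

\subsubsection{Induction on scales}
The exceptional balls have radius $K^{-1}$, and their number does not depend on $K$. We treat them by a two-ends induction in the manner of Wolff \cite{Wolff}. For the best constant $D(\lambda)$ over a rescaling invariant family of polynomial phases, this gives
\[
D(\lambda)\le C_1D(\lambda/K)+C_K\log\lambda.
\]
Smooth phases are reduced to polynomial ones by Taylor approximation, as in \cite{LY21}.

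\subsubsection{Generic pencils}
A violation of \eqref{eqn:strong} forces many coefficients of $M$ to vanish in suitable bases. We show that the number of these equations exceeds the freedom in choosing the bases.

\subsection{Outline of the paper}
Section \ref{sec:pencils} turns Definition \ref{defn:curved} into an inequality for singular values. Section \ref{sec:tools} collects the known results that we use, and Section \ref{sec:sublevel} proves the sublevel set estimate. Theorem \ref{thm:main} is proved in Sections \ref{sec:family} to \ref{sec:smooth}, and Theorem \ref{thm:generic} in Section \ref{sec:generic}. The appendix contains a lemma on semialgebraic maps.

\subsection{Notation}
\begin{enumerate}
\item $A\lesssim B$ and $A=O(B)$ mean $|A|\le CB$. Subscripts record further parameters on which $C$ depends.
\item $\norm\cdot$ is the Hilbert--Schmidt norm of a matrix, $\norm\cdot_{\rm op}$ is the operator norm, and $I_d$ is the identity matrix. Singular values of a linear map from $\R^m$ to a space of matrices refer to the Hilbert--Schmidt norm, and are ordered as $s_1\ge\dots\ge s_m$.
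\item A semialgebraic set has complexity at most $L$ if it is defined by at most $L$ polynomial equations and inequalities of degree at most $L$. The complexity of a map is that of its graph.
\item $2Q$ is the concentric double of a cube $Q$.
\end{enumerate}

\section{Preliminaries of pencils}\label{sec:pencils}

\subsection{A quantitative form of the curvature condition}

\begin{prop}\label{prop:quant}
Let $M_0$ be strongly curved. There are an open neighbourhood $\mathcal U$ of $M_0$ and a constant $C$ such that every $M\in\mathcal U$ is injective and strongly curved, and satisfies the following. If $A,B\in GL_d(\R)$ and $s_1\ge\dots\ge s_m$ are the singular values of $\tau\mapsto AM(\tau)B$, then
\begin{equation}\label{eqn:quant}
|\det A\det B|^{2m/d}\le C\,s_m^m\prod_{k=1}^ms_k.
\end{equation}
\end{prop}

\begin{proof}
Order an admissible pair so that $a$ is nonincreasing and $w$ is nondecreasing. The set of triples $(i,j,k)$ with $a_i+a_j>w_k$ is closed under decreasing any index. Hence the Gram--Schmidt process preserves the vanishing of the corresponding coefficients, and the bases in Definition \ref{defn:curved} may be taken orthonormal.

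For a pair $\beta$ of orthonormal bases, write $M^\beta_{ijk}=M(\tau_k)(e_i,e_j)$. The set of such pairs is compact. A finite covering argument gives $c>0$ and $\mathcal U$ such that for every $M\in\mathcal U$ and every $\beta$ there is $\beta'$ with
\[
(M_0)^{\beta'}_{ijk}\ne0\quad\Longrightarrow\quad|M^\beta_{ijk}|\ge c.
\]
Consequently, if
\begin{equation}\label{eqn:robust}
a_i+a_j\le w_k\quad\text{whenever }|M^\beta_{ijk}|\ge c,
\end{equation}
then $(a,w)$ is admissible for $M_0$ and so satisfies \eqref{eqn:strong}. In particular $M$ is strongly curved. It is injective, since $M(\tau_1)=0$ would make $a=0$, $w=(-1,0,\dots,0)$ admissible.

Now diagonalise simultaneously: $A^TA=L^TL$ and $BB^T=L^T\Delta^2L$, with $\Delta$ positive and diagonal. Put $Z=L^T\Delta L$, so that $\det Z=|\det A\det B|$. The matrix $M'=LM(\tau)L^T$ is symmetric, and therefore
\[
\norm{AM(\tau)B}^2=\sum_{i,j}(M'_{ij})^2\Delta_j^2\ge\sum_{i,j}(M'_{ij})^2\Delta_i\Delta_j=\tr\bigl(ZM(\tau)ZM(\tau)\bigr).
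\]
Let $(e_i)$ be an orthonormal eigenbasis of $Z$, with eigenvalues $\exp(2a_i)$. Let $(\tau_k)$ be an orthonormal basis of singular vectors. In these bases the last display gives
\[
\exp(a_i+a_j)\,|M^\beta_{ijk}|\le s_k.
\]
Thus \eqref{eqn:robust} holds with $w_k=\log(s_k/c)$. Since $2\bar a=d^{-1}\log\det Z$, the inequality \eqref{eqn:strong} is exactly \eqref{eqn:quant} with $C=c^{-2m}$.
\end{proof}

\subsection{Examples}

\begin{prop}\label{prop:example}
\leavevmode
\begin{enumerate}
\item Let $2m\le d$, and let $\ell_1,\dots,\ell_d$ be linear forms on $\R^m$, any $m$ of which are independent. Then $\operatorname{diag}(\ell_1,\dots,\ell_d)$ is strongly curved.
\item If $M$ is strongly curved and $\tau\ne0$, then $\operatorname{rank}M(\tau)>d/2$.
\end{enumerate}
\end{prop}

\begin{proof}
Adding $c$ to every $a_i$ and $2c$ to every $w_k$ changes nothing in Definition \ref{defn:curved}. We may thus assume $0=w_1\le\dots\le w_m$.

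(1) Let $k(i)$ be the least $k$ with $\ell_i(\tau_k)\ne0$. The monomial $\prod_it_{k(i)}$ is the lexicographic leading monomial of $\det M(\sum t_k\tau_k)$. Expanding this determinant in the basis $(e_i)$ gives $2\sum a_i\le\sum_iw_{k(i)}$. For $h\ge1$, at most $m-h$ of the indices $i$ have $k(i)>h$. Hence $2d\bar a\le m\bar w$, which implies \eqref{eqn:strong}.

(2) Take $\tau_1=\tau$, and let $e_1,\dots,e_j$ span $\ker M(\tau)$. Put $a_i=1$ for $i\le j$ and $a_i=0$ otherwise, and put $w=(0,2,\dots,2)$. This pair is admissible, and \eqref{eqn:strong} gives $2j<d$.
\end{proof}

\section{Main tools}\label{sec:tools}

\subsection{Wave packets}
Fix $g\in C_c^\infty(\R^d)$ supported in the unit ball, with $\norm g_2=1$. For $z=(\eta,p)\in\R^{2d}$ put
\[
g_z(\xi)=\lambda^{d/4}g(\lambda^{1/2}(\xi-\eta))e^{-i\lambda p\cdot\xi},\qquad Vf(z)=\Bigl(\frac\lambda{2\pi}\Bigr)^{d/2}\langle f,g_z\rangle.
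\]
By Plancherel's theorem, $V:L^2(\R^d)\to L^2(\R^{2d})$ is an isometry. Hence $f=V^*Vf$, and
\[
V^*F=\Bigl(\frac\lambda{2\pi}\Bigr)^{d/2}\int F(z)g_z\,dz\quad\text{satisfies}\quad\norm{V^*F}_2\le\norm F_2.
\]

\subsection{The visibility lemma}
For a $d\times d$ matrix $H$ and an invertible $2d\times2d$ matrix $\omega$, define
\begin{equation}\label{eqn:J}
J(H,\omega)=\det(RR^T)^{1/2},\qquad R=\begin{bmatrix}-H&I_d\end{bmatrix}\omega.
\end{equation}

\begin{thm}[Gressman {\cite[Lemma 1]{G22}}]\label{thm:visibility}
Let $\psi\ge0$ be an integrable Borel function on $\mathcal B=[-k,k)^{2d}$, where $k$ is a positive integer. There are a Borel function $\tilde\psi\ge0$, equal to $\psi$ almost everywhere, and a Borel map $\omega:\mathcal B\to\R^{2d\times2d}$ with $|\det\omega|\equiv1$, such that the following holds. For every polynomial map $\Gamma:\R^d\to\R^d$ of degree at most $N$, where $N\ge1$, writing $z=(\eta,\Gamma(\eta))$,
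\[
\int_{\{\eta:\,z\in\mathcal B\}}\tilde\psi(z)^{1/2}J(D\Gamma(\eta),\omega(z))\,d\eta\lesssim_dN^d\Bigl(\int_{\mathcal B}\psi\Bigr)^{1/2}.
\]
\end{thm}

This is the cited lemma for the map $\pi(\eta,p)=p-\Gamma(\eta)$. The coarea measure on $\{\pi=0\}$ is $d\eta$, and the quantity $\norm{d\pi}_\omega$ of \cite{G22} equals \eqref{eqn:J} by the Cauchy--Binet formula.

\subsection{Semialgebraic maps}
The next lemma is standard. A proof is given in Section \ref{sec:appendix}.

\begin{lem}\label{lem:semialg}
Let $\Omega\sub\R^m$ be open, and let $G:\Omega\to[-1,1]^k$ be a smooth semialgebraic map of complexity at most $L$. Let $s_1(t)\ge\dots\ge s_m(t)$ be the singular values of $DG(t)$. With constants depending only on $m,k,L$:
\begin{enumerate}
\item $\int_\Omega s_1\cdots s_m\,dt\lesssim1$.
\item For every $K\ge1$, the set $\{s_m>K\}$ is a union of $O(1)$ sets of diameter $O(K^{-1})$.
\end{enumerate}
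\end{lem}

\section{A uniform sublevel set estimate}\label{sec:sublevel}

\begin{prop}\label{prop:sublevel}
Let $\mathcal U$ be as in Proposition \ref{prop:quant}. Let $\Omega\sub\R^m$ be open, and let $H:\Omega\to\Sym_d$ be a smooth semialgebraic map of complexity at most $L$, with $DH(t)\in\mathcal U$ for all $t$. Let $|\det\omega|=1$ and $K\ge1$. Then $\Omega=\Omega^0\sqcup\Omega^1$, where $\Omega^0$ is a union of $O(1)$ sets of diameter $O(K^{-1})$ and
\[
\int_{\Omega^1}J(H(t),\omega)^{-4m/d}\,dt\lesssim K^m.
\]
The constants depend only on $\mathcal U$ and $L$.
\end{prop}

\begin{proof}
Let $R=R(t)$ and $J=J(t)$ be given by \eqref{eqn:J}, and set
\[
W=\omega^{-1}\begin{bmatrix}I_d&0\\H&I_d\end{bmatrix},\qquad P=\omega^{-1}\begin{bmatrix}I_d\\H\end{bmatrix}.
\]
Then $RP=0$ and $R\,\partial_\tau P=\partial_\tau H$. The matrix $P^TP$ is the upper left block of $W^TW$, and $RR^T$ is the lower right block of $(W^TW)^{-1}$. Since $|\det W|=1$, Jacobi's identity for complementary minors gives $\det P^TP=\det RR^T$. So the matrices
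\[
A=(RR^T)^{-1/2},\qquad B=(P^TP)^{-1/2}
\]
satisfy $\det A\det B=J^{-2}$.

Let $G(t)=PB^2P^T$ be the orthogonal projection onto the range of $P(t)$. Its entries lie in $[-1,1]$, and its complexity is bounded independently of $\omega$. We have $I_{2d}-G=R^TA^2R$ and $\partial_\tau G=S+S^T$, where
\[
S=(I_{2d}-G)(\partial_\tau P)B^2P^T=(AR)^T\bigl(A\,\partial_\tau H\,B\bigr)(PB)^T.
\]
The matrices $(AR)^T$ and $PB$ have orthonormal columns, and $S^2=0$. It follows that
\[
\norm{\partial_\tau G}=\sqrt2\,\norm{A\,\partial_\tau H\,B}.
\]
Let $s_k(t)$ be the singular values of $DG(t)$. Proposition \ref{prop:quant} now gives
\[
J^{-4m/d}\lesssim s_m^m\,s_1\cdots s_m.
\]
Define $\Omega^0=\{s_m>K\}$ and $\Omega^1=\{s_m\le K\}$, and apply Lemma \ref{lem:semialg}.
\end{proof}

{\it Remark.} The partition is defined by a semialgebraic condition on $t$, on $\omega$, and on any parameters on which $H$ depends semialgebraically. This makes all the sets used in Section \ref{sec:polynomial} Borel.

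\section{Family of phases}\label{sec:family}

\subsection{Normalised polynomial phases}
Write $x=(y,t)\in\R^d\times\R^m$. Fix $\mathcal U$ as in Proposition \ref{prop:quant}, an integer $N\ge3$, and constants $C_0,r>0$.

\begin{defn}\label{defn:family}
$\mathcal F$ is the family of real polynomials $\Psi(x,\xi)$ of degree at most $N$, with $\Psi(0,\xi)=0$, such that for all $x\in[-2,2]^n$ and $|\xi|\le2r$,
\begin{equation}\label{eqn:family}
|\partial_x\Psi|\le C_0,\qquad\norm{\partial_y\partial_\xi\Psi-I_d}_{\rm op}\le\tfrac12,\qquad M_{x,\xi}\in\mathcal U.
\end{equation}
Here the domain of $M_{x,\xi}$ is identified with $\R^m$ by taking the $t$-component.
\end{defn}

The coefficients of these polynomials are uniformly bounded. Fix a smooth function $\chi$ supported in $\{|\xi|<r\}$ and equal to $1$ on $\{|\xi|\le r/2\}$, and put
\[
T^\Psi_\lambda f(x)=\int e^{i\lambda\Psi(x,\xi)}\chi(\xi)f(\xi)\,d\xi.
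\]
For $\lambda>0$, let $D(\lambda)$ be the least constant such that
\[
\norm{T^\Psi_\lambda f}_{L^{q_0}([-1,1]^n)}\le D(\lambda)\lambda^{-n/q_0}\norm f_2\qquad\text{for all }\Psi\in\mathcal F,\ f\in L^2.
\]
Since $\norm{T^\Psi_\lambda f}_\infty\lesssim\norm f_2$, we have $D(\lambda)\lesssim\lambda^{n/q_0}$. By the second condition in \eqref{eqn:family}, H\"ormander's $L^2$ estimate \cite{Hormander} applies at each time:
\begin{equation}\label{eqn:L2}
\norm{T^\Psi_\lambda f(\cdot,t)}_{L^2([-1,1]^d)}\lesssim\lambda^{-d/2}\norm f_2,\qquad t\in[-1,1]^m.
\end{equation}

\fbox{Notation} Here and in Section \ref{sec:polynomial}, constants may depend on $\mathcal F$, $\chi$ and $g$. Any dependence on $K$ is shown explicitly.

\subsection{Rescaling invariance}
Let $K\ge2$, and let $Q\sub[-1,1]^n$ be a cube of side $2/K$ with centre $x_Q$. The phase
\[
\Psi_Q(x,\xi)=K\bigl(\Psi(x_Q+x/K,\xi)-\Psi(x_Q,\xi)\bigr)
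\]
satisfies $\partial_x\Psi_Q(x,\xi)=(\partial_x\Psi)(x_Q+x/K,\xi)$, and so it lies in $\mathcal F$. A change of variables gives
\begin{equation}\label{eqn:rescale}
\norm{T^\Psi_\lambda f}_{L^{q_0}(Q)}\le D(\lambda/K)\lambda^{-n/q_0}\norm f_2.
\end{equation}

\subsection{Cores of wave packets}
For fixed $t$ and $\eta$, the map $y\mapsto\partial_\xi\Psi(y,t,\eta)$ differs from the identity on $[-2,2]^d$ by a $\frac12$-Lipschitz map. In particular it is bi-Lipschitz.

For $z=(\eta,p)$ with $|\eta|<2r$, let $\Omega_z$ be the open set of $t\in(-1,1)^m$ for which the equation
\[
\partial_\xi\Psi(y,t,\eta)=p
\]
has a solution $y\in(-2,2)^d$. The solution is unique, and we call it $\gamma_z(t)$. For $|\eta|\ge2r$, put $\Omega_z=\emptyset$. The points $z$ with $\Omega_z\ne\emptyset$ lie in a fixed box $\mathcal B$.

The map $\gamma_z$ is smooth and semialgebraic of bounded complexity, and $|\gamma_z(t)-\gamma_z(t')|\lesssim|t-t'|$ for all $t,t'\in\Omega_z$. Put
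\[
H_z(t)=D^2_\xi\Psi(\gamma_z(t),t,\eta).
\]
Differentiating the equation for $\gamma_z$ shows that $v=(\partial_\tau\gamma_z,\tau)$ satisfies $(v\cdot\partial_x)\partial_\xi\Psi=0$. Hence
\begin{equation}\label{eqn:DH}
DH_z(t)=M_{(\gamma_z(t),t),\eta}\in\mathcal U.
\end{equation}

Let $\lambda\ge\lambda_0:=\max\{2,r^{-2}\}$ and $x=(y,t)\in(-1,1)^n$. Then $T^\Psi_\lambda g_z=0$ unless $|\eta|<2r$. Substituting $\xi=\eta+\lambda^{-1/2}\zeta$ and integrating by parts, we obtain for every $L$
\begin{equation}\label{eqn:packet}
|T^\Psi_\lambda g_z(x)|\lesssim_L\lambda^{-d/4}\bigl(1+\lambda^{1/2}|\partial_\xi\Psi(x,\eta)-p|\bigr)^{-L}.
\end{equation}
Moreover, for $|\eta|<2r$,
\begin{equation}\label{eqn:distance}
|\partial_\xi\Psi(x,\eta)-p|\ge
\begin{cases}\frac12|y-\gamma_z(t)|,&t\in\Omega_z,\\ \frac12,&t\notin\Omega_z.\end{cases}
\end{equation}
The second case follows from the contraction mapping principle on the unit ball centred at $y$.

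\section{The estimate for polynomial phases}\label{sec:polynomial}

\begin{thm}\label{thm:polynomial}
For every $\eps>0$ we have $D(\lambda)\lesssim_\eps(1+\lambda)^\eps$.
\end{thm}

Fix $\Psi\in\mathcal F$, $\lambda\ge\lambda_0$, an integer $K\ge2$, and $f$ with $\norm f_2=1$. Write $T=T^\Psi_\lambda$ and $F=Vf$.

\subsection{Choice of the weight}
Apply Theorem \ref{thm:visibility} to $\psi=|F|^2$ on $\mathcal B$, and redefine $F$ to be zero on the null set where $\tilde\psi\ne\psi$. For $t\in\Omega_z$ put
\[
J_z(t)=J(H_z(t),\omega(z)).
\]
Let $y'\in(-2,2)^d$ and $t\in(-1,1)^m$, and take $\Gamma(\eta)=\partial_\xi\Psi(y',t,\eta)$. At the point $z=(\eta,\Gamma(\eta))$ we have $\gamma_z(t)=y'$ and $D\Gamma(\eta)=H_z(t)$. Therefore
\begin{equation}\label{eqn:slice}
\int_{|\eta|<2r}|F(z)|\,J_z(t)\,d\eta\lesssim1,\qquad z=(\eta,\partial_\xi\Psi(y',t,\eta)).
\end{equation}
By \eqref{eqn:DH}, Proposition \ref{prop:sublevel} applies to $H_z$ and $\omega(z)$. It gives a partition $\Omega_z=\Omega_z^0\sqcup\Omega_z^1$, and by Chebyshev's inequality
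\begin{equation}\label{eqn:cheb}
|\{t\in\Omega^1_z:J_z(t)<\sigma\}|\lesssim K^m\sigma^{q_0-2},\qquad\sigma>0.
\end{equation}

\subsection{Two-ends decomposition}
Partition $[-1,1]^n$ into $K^n$ cubes $Q$ of side $2/K$. Define
\[
Z_Q=\{z:(\gamma_z(t),t)\in2Q\text{ for some }t\in\Omega_z^0\},\qquad f_Q=V^*(F1_{Z_Q}).
\]
Since $\gamma_z$ is Lipschitz, its graph over $\Omega_z^0$ is a union of $O(1)$ sets of diameter $O(K^{-1})$. So each $z$ lies in $O(1)$ of the sets $Z_Q$, and
\begin{equation}\label{eqn:orth}
\sum_Q\norm{f_Q}_2^2\lesssim1,
\end{equation}
with a constant independent of $K$.

Fix $Q$, and let $x=(y,t)$ be an interior point of $Q$. Set
\[
Y(t)=\{z\notin Z_Q:t\in\Omega_z^1\},\qquad U(y,t)=TV^*(F1_{Y(t)})(y,t).
\]
Suppose that $z\notin Z_Q\cup Y(t)$. Then either $t\notin\Omega_z$, or $t\in\Omega_z^0$ and $|y-\gamma_z(t)|\ge K^{-1}$. By \eqref{eqn:packet}, \eqref{eqn:distance} and the Cauchy--Schwarz inequality, these $z$ contribute negligibly. Thus
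\begin{equation}\label{eqn:decomp}
Tf=Tf_Q+U+O_K(\lambda^{-n})\qquad\text{on }Q.
\end{equation}

\subsection{Dyadic decomposition}
Let $j_*$ be the least positive integer with $2^{j_*}\ge\lambda^{d/4}$. Split $Y(t)$ into sets $Y_j(t)$, $0\le j\le j_*$, according to whether
\[
J_z(t)\ge1\ \ (j=0),\qquad2^{-j}\le J_z(t)<2^{1-j}\ \ (0<j<j_*),\qquad J_z(t)<2^{1-j}\ \ (j=j_*).
\]
Let $U=\sum_jU_j$ be the corresponding decomposition.

\subsubsection{The $L^\infty$ bound}
We claim that
\begin{equation}\label{eqn:Linfty}
\norm{U_j}_{L^\infty(Q)}\lesssim2^j\lambda^{-d/4}.
\end{equation}
For $j=j_*$ this follows from the trivial bound $|U_j|\lesssim\norm F_2$. For $j<j_*$ we have $1\le2^jJ_z(t)$ on $Y_j(t)$. Hence \eqref{eqn:packet} and \eqref{eqn:distance} give
\[
|U_j(y,t)|\lesssim2^j\lambda^{d/4}\int_{\{z:\,t\in\Omega_z\}}|F(z)|J_z(t)\bigl(1+\lambda^{1/2}|y-\gamma_z(t)|\bigr)^{-d-1}dz.
\]
For fixed $\eta$, change variables from $p$ to $y'=\gamma_z(t)$. The Jacobian is comparable to $1$. Integrating first in $\eta$ and using \eqref{eqn:slice}, we get
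\[
|U_j(y,t)|\lesssim2^j\lambda^{d/4}\int_{\R^d}\bigl(1+\lambda^{1/2}|y-y'|\bigr)^{-d-1}dy'\lesssim2^j\lambda^{-d/4}.
\]

\subsubsection{The $L^2$ bound}
The set $Y_j(t)$ does not depend on $y$, so we may apply \eqref{eqn:L2} for each $t$. By Fubini's theorem and \eqref{eqn:cheb},
\begin{equation}\label{eqn:L2j}
\norm{U_j}_{L^2(Q)}^2\lesssim\lambda^{-d}\int|F(z)|^2\,|\{t:z\in Y_j(t)\}|\,dz\lesssim K^m2^{-j(q_0-2)}\lambda^{-d}.
\end{equation}
For $j=0$ we have used only that $t\in(-1,1)^m$.

\subsubsection{Combining the two bounds}
Since $d(q_0-2)/4=m$, the estimates \eqref{eqn:Linfty} and \eqref{eqn:L2j} give
\[
\norm{U_j}_{L^{q_0}(Q)}^{q_0}\le\norm{U_j}_{L^\infty(Q)}^{q_0-2}\norm{U_j}_{L^2(Q)}^2\lesssim K^m\lambda^{-n}.
\]
Summing in $j$, we obtain
\begin{equation}\label{eqn:U}
\norm U_{L^{q_0}(Q)}\lesssim_K\lambda^{-n/q_0}\log\lambda.
\end{equation}

\subsection{Iteration}
By \eqref{eqn:rescale}, \eqref{eqn:orth} and the inclusion $\ell^2\sub\ell^{q_0}$,
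\[
\Bigl(\sum_Q\norm{Tf_Q}_{L^{q_0}(Q)}^{q_0}\Bigr)^{1/q_0}\le C_1D(\lambda/K)\lambda^{-n/q_0},
\]
where $C_1\ge2$ is independent of $K$. Together with \eqref{eqn:decomp} and \eqref{eqn:U}, this yields
\[
D(\lambda)\le C_1D(\lambda/K)+C_K\log\lambda,\qquad\lambda\ge\lambda_0.
\]
Choose $K$ with $C_1\le K^{\eps/2}$. After at most $1+\log\lambda/\log K$ steps we reach the range below $\lambda_0$, where $D\lesssim1$. Hence $D(\lambda)\lesssim_\eps\lambda^{\eps/2}\log\lambda$ for $\lambda\ge\lambda_0$, and Theorem \ref{thm:polynomial} follows. \qed

\section{The estimate for smooth phases}\label{sec:smooth}

We now prove Theorem \ref{thm:main}. Constants may depend on $\Psi$ and $b$.

\subsection{Preliminary reductions}
By a partition of unity, we may assume that $b$ is supported very near one point of its original support. After a linear change in $x$, we have $\partial_y\partial_\xi\Psi=I_d$ and $\partial_t\partial_\xi\Psi=0$ at this point. Let $M_0$ be the curvature pencil there, and take $\mathcal U$ from Proposition \ref{prop:quant}. We may assume that
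\[
\norm{\partial_y\partial_\xi\Psi-I_d}_{\rm op}\le\tfrac14,\qquad M_{x,\xi}\in\mathcal U
\]
on a compact neighbourhood $\mathcal W$ of the support of $b$.

Since $M_0$ is injective, for every unit vector $v$ some first or second order $\xi$-derivative of $v\cdot\partial_x\Psi$ is nonzero at the chosen point. If the support of $b$ is small enough, the van der Corput lemma \cite[Chapter VIII, Proposition 5]{Stein93} therefore shows that the kernel of $T_\lambda T_\lambda^*$ satisfies
\begin{equation}\label{eqn:kernel}
|\mathcal K(x,x')|\lesssim(1+\lambda|x-x'|)^{-1/2}.
\end{equation}

\subsection{Polynomial approximation}

\begin{prop}\label{prop:local}
If $Q$ is a cube of side $\rho\in[\lambda^{-1},1]$, then for every $\eps>0$,
\[
\norm{T_\lambda f}_{L^{q_0}(Q)}\lesssim_\eps(\lambda\rho)^\eps\lambda^{-n/q_0}\norm f_2.
\]
\end{prop}

\begin{proof}
Let $\mu=\lambda\rho$ and $\kappa=c\mu^{-\eps}$, where $c=c(\eps)$ is small. Put $\rho'=\kappa\rho$, and fix an integer $N\ge\max\{3,1/\eps\}$. At the cost of a factor $O_\eps(\mu^{(n+d)\eps})$, we may replace $Q$ by a cube $x_0+[-\rho',\rho']^n$ and assume that $f$ is supported in $\xi_0+[-\kappa,\kappa]^d$. Only products of cubes that meet the support of $b$ matter, so we may assume that the doubled product lies in $\mathcal W$.

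Let $P$ be the Taylor polynomial of $\Psi$ of degree $N$ at $(x_0,\xi_0)$. Define
\[
\tilde\Psi(x,\xi)=\frac{\Psi(x_0+\rho'x,\xi_0+\xi)-\Psi(x_0,\xi_0+\xi)}{\rho'},
\]
and define $\tilde P$ in the same way from $P$. The polynomial $P$ has coefficients $O_N(1)$ and the same $3$-jet as $\Psi$ at $(x_0,\xi_0)$. Hence, if $C_0$ is large, $r$ is small and $c\ll r$, all depending only on $N$ and $\Psi$, then $\tilde P\in\mathcal F$ and $\chi=1$ on $[-\kappa,\kappa]^d$.

The function $\partial_x(\Psi-P)$ vanishes to order $N$ at $(x_0,\xi_0)$, and $\rho'\le\kappa$. So the function
\[
(x,\zeta)\mapsto\lambda\rho'(\tilde\Psi-\tilde P)(x,\kappa\zeta)
\]
and each of its derivatives are $O_\eps(\mu\kappa^N)=O_\eps(1)$ on $[-2,2]^{n+d}$. It follows that on $[-1,1]^{n+d}$ the amplitude
\[
b(x_0+\rho'x,\xi_0+\kappa\zeta)\,e^{i\lambda\rho'(\tilde\Psi-\tilde P)(x,\kappa\zeta)}
\]
is given by a Fourier series whose coefficients have $\ell^1$ norm $O_\eps(1)$. Each character is a unimodular function of $x$ times a unimodular function of $\xi$. The latter can be absorbed into $f$, as can the factor $e^{i\lambda\Psi(x_0,\cdot)}$. By Theorem \ref{thm:polynomial}, the norm of the localised operator is
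\[
\lesssim_\eps(\rho')^{n/q_0}D(\lambda\rho')(\lambda\rho')^{-n/q_0}\lesssim_\eps\mu^\eps\lambda^{-n/q_0}.
\]
Since $\eps$ is arbitrary, the proposition follows.
\end{proof}

The case $\rho=1$ is the assertion of Theorem \ref{thm:main} for $q=q_0$.

\subsection{Removal of the $\eps$ loss}
Take a Whitney decomposition of $\R^n\times\R^n$ relative to the diagonal, stopped at scale $\lambda^{-1}$. This gives $T_\lambda T_\lambda^*=\sum_{k\ge0}S_k$, where $S_k$ is a sum of operators $1_QT_\lambda T^*_\lambda1_{Q'}$ over pairs of cubes of side $2^k/\lambda$. Each cube occurs in $O(1)$ pairs, and for $k\ge1$ the two cubes are at distance $\gtrsim2^k/\lambda$. As $b$ has small support, only sides at most $1$ occur.

By Proposition \ref{prop:local} with the inclusion $\ell^{q_0'}\sub\ell^{q_0}$, and by \eqref{eqn:kernel},
\[
\norm{S_k}_{L^{q_0'}\to L^{q_0}}\lesssim_\eps2^{2k\eps}\lambda^{-2n/q_0},\qquad\norm{S_k}_{L^1\to L^\infty}\lesssim2^{-k/2}.
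\]
For $q>q_0$ put $\theta=q_0/q<1$. Interpolation gives
\[
\norm{S_k}_{L^{q'}\to L^q}\lesssim_\eps2^{2k\eps\theta-k(1-\theta)/2}\lambda^{-2n/q}.
\]
This is summable in $k$ when $\eps$ is small. We obtain \eqref{eqn:main}, which completes the proof of Theorem \ref{thm:main}. \qed

\section{Generic pencils}\label{sec:generic}

It remains to prove Theorem \ref{thm:generic}. We assume throughout that $d$ is large. Set
\[
l=\begin{cases}\lfloor d/9\rfloor,&100\le m\le d^2/200,\\ \lfloor0.48\,d\rfloor,&d^2/200<m\le d^2/9.\end{cases}
\]
In both cases,
\begin{equation}\label{eqn:l}
l^2\ge2(m+d).
\end{equation}

\subsection{The exceptional set}
A {\it staircase} is a nonempty subset $S$ of $\{(i,j):1\le i\le j\le d\}$ that is closed under decreasing the indices within this set. For $1\le h\le m$, we say that $M$ has an {\it $(h,S)$-hole} if there are an $h$-dimensional subspace $E\sub\R^m$ and a basis $(e_i)$ of $\R^d$ such that
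\[
M(\tau)(e_i,e_j)=0\qquad\text{for all }\tau\in E,\ (i,j)\in S.
\]
For fixed $E$ and $(e_i)$, these are $h|S|$ independent linear conditions on $M$. The choice of $E$ involves $h(m-h)$ parameters. Let $\nu(S)$ be the dimension of the family of subspaces of $\Sym_d$ cut out by $S$ as the basis varies. The pencils with an $(h,S)$-hole then form a semialgebraic set, and it has codimension greater than $d$ provided that
\begin{equation}\label{eqn:exceptional}
h\bigl(|S|-(m-h)\bigr)>\nu(S)+d.
\end{equation}

We use two bounds for $\nu$. At most $|S|$ basis vectors occur in the conditions, so
\begin{equation}\label{eqn:nu1}
\nu(S)\le d|S|.
\end{equation}
For $u\le v$, let $S(u,v)=\{(i,j):i\le j,\ i\le u,\ j\le v\}$. The conditions for this staircase depend only on two nested subspaces, of dimensions $u$ and $v$. Thus
\begin{equation}\label{eqn:nu2}
|S(u,v)|\ge uv/2,\qquad\nu(S(u,v))\le u(v-u)+v(d-v).
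\end{equation}

Let $\mathcal Z$ be the set of pencils that have a hole satisfying \eqref{eqn:exceptional}, or for which some $M(\tau)$ with $\tau\ne0$ has corank at least $l$. The latter condition has codimension at least $l(l+1)/2-(m-1)$, which exceeds $d$ by \eqref{eqn:l}. So $\mathcal Z$ is semialgebraic, has codimension greater than $d$, and is invariant under $GL_d\times GL_m$.

\subsection{Preliminary reduction}
Let $M\notin\mathcal Z$, and let $(a,w)$ be admissible. As before, we may assume that
\[
a_1\ge\dots\ge a_d,\qquad0=w_1\le\dots\le w_m.
\]
Our task is to show that
\begin{equation}\label{eqn:goal}
\sum_{i=1}^da_i\le\frac d4\,\bar w.
\end{equation}

If $a_u+a_v>0$, then $M(\tau_1)$ has a $u\times v$ block of zeros, and so its corank is at least $u+v-d$. Hence $a_u+a_v\le0$ whenever $u+v\ge d+l$. Pairing $i$ with $d+l'+1-i$, we find
\begin{equation}\label{eqn:tail}
\sum_{i>l'}a_i\le0\qquad\text{for every integer }l'\ge l.
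\end{equation}

\subsection{The case $100\le m\le d^2/200$}
Let $l'=d-8l$, so that $l\le l'\le\min\{8l,d/8\}$. For $1\le u\le l$, put
\[
v_u=d+1-8u,\qquad r_u=\Bigl\lfloor\frac{um}{2l}\Bigr\rfloor,\qquad h_u=m-r_u.
\]
Then $v_u>l$ and $h_u\ge m/2\ge50$. By \eqref{eqn:l}, we also have $r_u\le ul/4\le uv_u/4$. For $S=S(u,v_u)$, the bounds \eqref{eqn:nu2} give
\[
h_u(|S|-r_u)\ge\tfrac{25}2uv_u,\qquad\nu(S)+d\le9uv_u+8u\le10uv_u.
\]
So \eqref{eqn:exceptional} holds, and $M$ has no $(h_u,S)$-hole. By admissibility, this forces
\[
a_u+a_{v_u}\le w_{m-r_u}.
\]
The function $s\mapsto w_{m-\lfloor s\rfloor}$ is nonnegative and nonincreasing on $[0,m)$, with integral $m\bar w$. Summing in $u$ therefore gives
\begin{equation}\label{eqn:pairs}
\sum_{u=1}^l(a_u+a_{v_u})\le2l\bar w.
\end{equation}

The indices greater than $l'$ form $l$ blocks of length $8$, which begin at the $v_u$. By monotonicity and \eqref{eqn:tail},
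\[
\sum_{u\le l}a_u\ge\frac l{l'}\sum_{i\le l'}a_i,\qquad\sum_{u\le l}a_{v_u}\ge\frac18\sum_{i>l'}a_i\ge\frac l{l'}\sum_{i>l'}a_i.
\]
With \eqref{eqn:pairs}, this yields $\sum_ia_i\le2l'\bar w\le d\bar w/4$, which is \eqref{eqn:goal}.

\subsection{The case $d^2/200<m\le d^2/9$}
For $s\ge0$, let
\[
S_s=\{(i,j):i\le j\le l,\ a_i+a_j>s\},\qquad h_s=\#\{k:w_k\le s\}\ge1.
\]
If $S_s$ is nonempty, then $M$ has an $(h_s,S_s)$-hole. Thus \eqref{eqn:exceptional} fails, and by \eqref{eqn:nu1},
\[
h_s\bigl(|S_s|-(m-h_s)\bigr)\le2d|S_s|.
\]
If $h_s\ge m/50$, this gives $m-h_s\ge(1-100d/m)|S_s|\ge0.98|S_s|$. Otherwise, $m-h_s\ge0.98m$. Both $m$ and $|S_s|$ are at most $l(l+1)/2$, so in every case
\[
m-h_s\ge\frac{1.96\,m}{l(l+1)}|S_s|.
\]
We integrate this over $s\ge0$, using
\[
\int_0^\infty(m-h_s)\,ds=m\bar w,\qquad\int_0^\infty|S_s|\,ds\ge\sum_{i\le j\le l}(a_i+a_j)=(l+1)\sum_{i\le l}a_i.
\]
Together with \eqref{eqn:tail}, this gives
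\[
\sum_{i=1}^da_i\le\sum_{i\le l}a_i\le\frac l{1.96}\,\bar w\le\frac d4\,\bar w.
\]
Hence \eqref{eqn:goal} holds, and Theorem \ref{thm:generic}(1) is proved.

\subsection{Generic immersions}
Fix the $1$-jet of an immersion at a point. The second fundamental form is then a surjective linear function of the second derivatives. So in each chart of $X$, the $2$-jets of immersions whose second fundamental form lies in $\mathcal Z$ form a semialgebraic set of codimension greater than $d$. This set is a finite union of submanifolds, each of codimension greater than $d$.

By Thom's jet transversality theorem \cite[Chapter II, Theorem 4.9]{GG}, the immersions whose $2$-jets avoid these submanifolds are dense among all immersions. They are strongly curved everywhere. This property is open, by Proposition \ref{prop:quant} and the compactness of $X$. Corollary \ref{cor:extension} now gives Theorem \ref{thm:generic}(2). \qed

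\section{Appendix}\label{sec:appendix}

We prove Lemma \ref{lem:semialg} using cylindrical decomposition; see \cite[Chapter 2]{BCR}. A semialgebraic set of bounded complexity is a union of $O(1)$ cells. Each cell is a point, or the image of an open cube under a semialgebraic homeomorphism of bounded complexity.

\begin{proof}[Proof of Lemma \ref{lem:semialg}]
(1) By the Cauchy--Binet formula, $s_1\cdots s_m\le\sum_\alpha|\det DG_\alpha|$, where $G_\alpha$ runs over the choices of $m$ coordinates of $G$. A point at which $\det DG_\alpha\ne0$ is isolated in its fibre, so each fibre contains $O(1)$ such points. Since $G_\alpha$ takes values in $[-1,1]^m$, the area formula gives $\int|\det DG_\alpha|\lesssim1$.

(2) The complexity of $\{s_m>K\}$ is bounded independently of $K$. Decompose this set into $O(1)$ cells. Any two points of a cell are joined inside it by a continuous semialgebraic path $\gamma$ of bounded complexity, which is $C^1$ outside a finite set. Each coordinate of $G\circ\gamma$ is bounded by $1$ and has $O(1)$ intervals of monotonicity. Hence
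\[
K\int|\gamma'|\le\int|(G\circ\gamma)'|\lesssim1,
\]
and the cell has diameter $O(K^{-1})$.
\end{proof}

\end{document}
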